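\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The Wulff Problem in a Convex Container]{The Wulff Problem in a Three-Dimensional Convex Container for Arbitrary Surface Tensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The subsets of a convex body in $\R^3$ which have least anisotropic surface energy for their volume are shown to be convex and unique up to translation. This holds for every volume and every convex surface tension, crystalline ones included. The minimizers are described in terms of Minkowski and Blaschke addition. These results are deduced from a new sharp extension of the Wulff inequality, together with its equality cases.
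\end{abstract}
\maketitle

\section{Introduction}

Let $W\subset\R^n$ be a convex body with the origin in its interior and let $\varphi$ be its support function. The {\it surface energy} of a set $E$ of finite perimeter is
\[P(E)=\int_{\partial^*E}\varphi(\nu_E)\,d\HH^{n-1},\]
where $\nu_E$ is the outer unit normal. By Wulff's theorem, the homothets of $W$ are the only sets of least surface energy for their volume (see, e.g., \cite[Chapter 20]{maggi}). If $W$ is the unit ball, then $P$ is the perimeter. If $W$ is a polytope, then $P$ is called {\it crystalline}.

Much less is known when $E$ is confined to a convex body $C$ into which no homothet of $W$ of the prescribed volume fits. The basic question is whether the minimizers are still convex and unique. For the perimeter this question was studied by Stredulinsky and Ziemer \cite{sz}. For general $W$ it is the hard wall case of Almgren's problem on the shape of a crystal in a convex potential (see \cite{fm,mccann}).

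In the plane the answer is affirmative \cite{besi,mccann,nss}, since taking the convex hull of a connected set does not increase $P$. This fails for $n\geq3$. For the perimeter, convexity was proved in \cite{sz} when a great circle of the largest ball in $C$ lies on $\partial C$, and by Rosales \cite{rosales} when $C$ is a body of revolution. Alter, Caselles, and Chambolle \cite{ac,acc} treated all volumes not smaller than that of the Cheeger set of $C$, and Caselles, Chambolle, Moll, and Novaga \cite{ccmn} carried this approach over to anisotropic norms. In that range the volume constraint can be replaced by a Lagrange multiplier, which leads to a convex variational problem. For smaller volumes no such reduction is available. For convex potentials, De Philippis and Goldman \cite{dpg} proved, under regularity assumptions, that minimizers of every volume are connected.

In this article the container problem is solved in $\R^3$. Neither $W$ nor $C$ is required to be smooth, strictly convex or symmetric. We write $V$ for volume, and $h_K$ and $S_K$ for the support function and the surface area measure of a convex body $K$. Sets of finite perimeter which differ by a null set are identified.

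\begin{theorem}\label{main}
Let $C\subset\R^3$ be a convex body and let $0<v<V(C)$. Up to translation, there is exactly one subset of $C$ of volume $v$ with least surface energy. It is a convex body of the form
\begin{equation}\label{form}
K_0=r(W+L),
\end{equation}
where $r>0$ and $L$ is a convex body such that $S_L-S_W$ is a nonnegative measure concentrated on $\{h_{K_0}=h_C\}$. Conversely, every body $K_0\subseteq C$ of this form has least surface energy among the subsets of $C$ of its volume.
\end{theorem}

The measure $S_L-S_W$ represents the pressure exerted by the walls. Theorem \ref{main} is derived from an inequality in which this pressure is prescribed instead of the container. A finite nonnegative Borel measure $\sigma$ on $S^2$ is {\it centered} if $\int\xi\,d\sigma(\xi)=0$. By Minkowski's existence theorem, there is then a convex body $L_\sigma$ with
\[S_{L_\sigma}=S_W+\sigma .\]
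For a bounded set $E\subset\R^3$ of finite perimeter and positive volume, let $h_E(\xi)$ be the essential supremum of $x\cdot\xi$ on $E$, and put
\[J_\sigma(E)=P(E)-V(E)+\int_{S^2}h_E\,d\sigma .\]

\begin{theorem}\label{ineq}
If $\sigma$ is centered and $E\subset\R^3$ is a bounded set of finite perimeter and positive volume, then
\begin{equation}\label{mainineq}
\max_{t>0}J_\sigma(tE)\geq J_\sigma(W+L_\sigma),
\end{equation}
with equality if and only if $E$ is homothetic to $W+L_\sigma$.
\end{theorem}

For $\sigma=0$, inequality (\ref{mainineq}) is the Wulff inequality $P(E)^3\geq27\,V(W)V(E)^2$.

The proof passes from $E$ to an inner parallel set, as is done in the planar Cheeger problem \cite{klr,lns}. In $\R^3$ the error in this step is governed by total mean curvature. Topping \cite{topping} recently bounded the total mean curvature of a connected surface from below by its mean width (see also Miura \cite{miura}), and Fogagnolo and Mazzieri \cite{foma} and Luo and Wei \cite{luowei} combined this bound with outward minimizing hulls. In Section 3 we prove an anisotropic version of Topping's estimate, using the component function of Li and Li \cite{lili}. What remains after this step is a problem on a functional which is linear under Minkowski addition, and it is settled by Minkowski's mixed volume inequality. The equality cases come from the same inequality. No second variation and no regularity theory for minimizers is involved, which is why crystalline energies are covered. The argument is specific to three dimensions and to hard walls, and we make no claim about Almgren's problem for general convex potentials.

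Some consequences are collected in Section 6. One of them is an explicit solution in a tetrahedron. Recall that the {\it Blaschke sum} $K\,\#\,K'$ is the convex body with surface area measure $S_K+S_{K'}$.

\begin{corollary}\label{poly}
If $W$ and $C$ are polytopes, then every minimizer is a polytope. If $W$ is arbitrary and $C$ is a tetrahedron, then every minimizer of volume less than $V(C)$ is homothetic to $W+(W\,\#\,sC)$ for some $s\geq0$.
\end{corollary}

\section{Background material}

We list here the facts on convex bodies and on sets of finite perimeter which are used below. General references are \cite{schneider} and \cite{afp,maggi}, respectively.

A {\it convex body} is a compact convex subset of $\R^3$ with interior points. Minkowski's inequality states that
\begin{equation}\label{mink}
\int_{S^2}h_Q\,dS_L\geq3\,V(Q)^{1/3}V(L)^{2/3}
\end{equation}
for convex bodies $Q$ and $L$, with equality if and only if they are homothetic. Every centered measure which is not concentrated on a great circle is the surface area measure of a convex body. This body is unique up to translation. If its centroid is fixed, it depends continuously on the measure in the weak topology.

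The {\it Wulff shape} of $h\in C(S^2)$ is $[h]=\{x: x\cdot\xi\leq h(\xi)\mbox{ for all }\xi\in S^2\}$. If $[h]$ has interior points, then $S_{[h]}$ is concentrated on $\{h_{[h]}=h\}$, and Aleksandrov's lemma \cite[Section 7.5]{schneider} gives
\begin{equation}\label{alek}
\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}V([h+\varepsilon\psi])=\int_{S^2}\psi\,dS_{[h]},\qquad\psi\in C(S^2).
\end{equation}
We always have $S_Q\leq S_{Q+Q'}$. From the definition of the surface area measure,
\begin{equation}\label{local}
Q\subseteq Q'\quad\Longrightarrow\quad S_Q\leq S_{Q'}\ \mbox{ on }\{h_Q=h_{Q'}\}.
\end{equation}
The matrix $R_Q=\nabla^2h_Q+h_QI$, where $\nabla^2$ is the Hessian on $S^2$, exists almost everywhere and is positive semidefinite. Its determinant $s_Q$ is the density of the absolutely continuous part of $S_Q$. Hence,
\begin{equation}\label{root}
\sqrt{s_{Q+Q'}}\geq\sqrt{s_Q}+\sqrt{s_{Q'}}\qquad\mbox{a.e.}
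\end{equation}
Since the Hessians of two convex functions agree almost everywhere on the set where the functions coincide,
\begin{equation}\label{hull}
s_{\conv(Q\cup Q')}\geq\min\{s_Q,s_{Q'}\}\qquad\mbox{a.e.}
\end{equation}

Throughout, $\omega=V(W)$. We call $W$ {\it smooth} if its boundary is $C^\infty$ with positive curvature. For a nonempty compact set $A$, let
\[w(A)=\int_{S^2}h_A\,dS_W,\qquad h_A(\xi)=\max_{x\in A}x\cdot\xi .\]
This anisotropic mean width is nonnegative, monotone, translation invariant and Minkowski additive, and $w(W)=3\omega$. For a convex body $Q$ we have $P(Q)=\int\varphi\,dS_Q$ and
\begin{equation}\label{steiner}
\begin{split}
V(Q+W)&=V(Q)+P(Q)+w(Q)+\omega,\\
P(Q+W)&=P(Q)+2w(Q)+3\omega .
\end{split}
\end{equation}

The energy $P$ is lower semicontinuous under $L^1$ convergence. For bounded sets $E,G$ of finite perimeter and convex $Q$,
\begin{equation}\label{submod}
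P(E\cap G)+P(E\cup G)\leq P(E)+P(G),\qquad P(E\cap Q)\leq P(E).
\end{equation}
If $u\geq0$ is Lipschitz with compact support and $\eta$ is a bounded Borel function, then the coarea formula reads
\begin{equation}\label{coarea}
\int_{\R^3}\eta(u)\,\varphi(-\nabla u)\,dx=\int_0^\infty\eta(s)\,P(\{u>s\})\,ds .
\end{equation}

A bounded set $E$ of finite perimeter is {\it outward minimizing} if $P(E)\leq P(G)$ for all bounded $G\supseteq E$. By (\ref{submod}), this is equivalent to $P(E\cap G)\leq P(G)$ for all bounded $G$. Thus countable intersections of outward minimizing sets are outward minimizing. If $E$ is a bounded set of finite perimeter and positive volume, let $E^*$ minimize $P$ among the sets lying between $E$ and $[h_E]$. By (\ref{submod}), $E^*$ is outward minimizing, and
\begin{equation}\label{star}
E\subseteq E^*,\qquad P(E^*)\leq P(E),\qquad h_{E^*}=h_E .
\end{equation}

An outward minimizing set $E$ differs by a null set from the open set
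\[E^\circ=\{x: V(B_\rho(x)\setminus E)=0\mbox{ for some }\rho>0\}.\]
Indeed, let $y(\rho)=V(B_\rho(x)\setminus E)$. Comparing $E$ with $E\cup B_\rho(x)$ and applying the isoperimetric inequality to $B_\rho(x)\setminus E$, we get $y'\geq c\,y^{2/3}$ a.e., with $c=c(W)>0$. If $x\notin E^\circ$, then $y(\rho)\geq(c\rho/3)^3$, so $x$ is not a density point of $E$. We always represent an outward minimizing set by $E^\circ$.

\section{Total mean curvature and coverings by convex sets}

Suppose for the moment that $W$ is smooth. Let $\Sigma\subset\R^3$ be a smooth closed connected embedded surface with outer unit normal $\nu$ and Gauss curvature $\kappa=\det d\nu$. Its {\it anisotropic mean curvature} is
\[H=\dv_\Sigma\nabla\varphi(\nu)=\tr(R_W(\nu)\,d\nu),\]
and we write $H^+=\max\{H,0\}$. When $W$ is a ball, the next lemma is Topping's theorem \cite{topping}. The function $T$ in its proof and the differential inequality for $T$ appear, in the isotropic case, in \cite{lili}.

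\begin{lemma}\label{top}
If $W$ is smooth, then
\begin{equation}\label{topineq}
\int_\Sigma H^+\varphi(\nu)\,d\HH^2\geq2\,w(\Sigma).
\end{equation}
\end{lemma}

\begin{proof}
Both sides are continuous under $C^2$ convergence. Approximating a defining function by polynomials, we may assume that $\Sigma$ is analytic and semialgebraic. We use the standard properties of semialgebraic sets \cite{bcr,shiota}. Let $F$ be the compact domain bounded by $\Sigma$ and let $\rho>\max_F|x|$. Denote by $b(\xi,t)$ the number of components of $F\cap\{x\cdot\xi\geq t\}$ and put
\[T(\xi)=-\rho+\int_{-\rho}^\infty b(\xi,t)\,dt\ \geq\ h_\Sigma(\xi).\]

{\it Step 1.} Fix $\xi$ such that $N=\nu^{-1}(\xi)$ is finite. We call $x\cdot\xi$ the height of $x$ and write $F_t=F\cap\{x\cdot\xi\geq t\}$ and $F_t^+=F\cap\{x\cdot\xi>t\}$. A highest point of a component of either set belongs to $N$. Consider an abstract tree whose vertex set $M\subset F$ is finite and contains $N$, and whose edges are paths $\gamma$ in $F$. The vertices and edges contained in $F_t$ form a forest which meets every component of $F_t$. Hence $b(\xi,t)$ is at most the number of these vertices minus the number of these edges. Integration yields
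\begin{equation}\label{tree}
T(\xi)\leq\sum_{x\in M}x\cdot\xi-\sum_\gamma\min_{p\in\gamma}p\cdot\xi .
\end{equation}

We construct a tree with $M=N$ for which equality holds. Let $\Gamma_t$ be the bipartite graph whose vertices are the components $U$ of $F_t^+$ and the points $x\in N$ of height $t$, with $x$ joined to $U$ if $x\in\overline U$. Near a point $z\in F_t\setminus N$, the set $F_t$ lies in the closure of one component $U$ and meets the closure of no other. This is clear if $z\notin\Sigma$. If $z\in\Sigma$, it holds because the direction $\xi-\nu(z)$ points strictly into $F$ and strictly increases the height. Consequently, the components of $F_t$ correspond bijectively to those of $\Gamma_t$.

Choose a spanning forest of each $\Gamma_t$. For each of its edges $xU$, choose a path which starts at $x$, then runs in $U$, and ends at a point of $N\cap U$. As $t$ decreases, we see inductively that the points of $N$ and the chosen paths in $F_t$ form a forest with exactly one tree in each component of $F_t$. We obtain a tree with equality in (\ref{tree}), and on each of its edges the height is minimal only at the starting point. Thus
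\begin{equation}\label{formula}
T(\xi)=y\cdot\xi,\qquad y=\sum_{x\in N}\varepsilon_x\,x,
\end{equation}
where $1-\varepsilon_x$ is the number of edges starting at $x$. Suppose that $\kappa(x)\neq0$ and $t=x\cdot\xi$. Near $x$, the set $F_t^+$ has no, two, or one component, according as $x$ is a convex, saddle, or concave point. Hence $\varepsilon_x\in\{0,\sgn\kappa(x)\}$.

We also note that $T$ is lower semicontinuous at $\xi$. If $t$ is not the height of a point of $N$, then every component of $F_t$ meets $F_t^+$, and distinct components of $F_t$ lie in distinct components of $F_{t-\delta}$ for small $\delta>0$. Hence $b(\xi',t)\geq b(\xi,t)$ for $\xi'$ close to $\xi$, and Fatou's lemma applies.

{\it Step 2.} By Hardt's triviality theorem, $T$ is semialgebraic. Since $\kappa$ is analytic and not identically zero, only finitely many fibers of $\nu$ are infinite. We can therefore partition $S^2$ into finitely many points, analytic arcs of finite length, and open cells, with the following properties. The fibers of $\nu$ over the arcs are finite. On each cell, $T$ is analytic and $\nu^{-1}$ consists of finitely many analytic branches $x_j(\xi)$ on which $\kappa\neq0$. These branches extend continuously to the arcs from either side.

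By (\ref{formula}) and analyticity, on each cell $T(\xi)=\sum_j\varepsilon_j\,x_j(\xi)\cdot\xi$ with constants $\varepsilon_j\in\{0,\sgn\kappa(x_j)\}$. The spherical gradient of $x_j(\xi)\cdot\xi$ is the tangential part of $x_j(\xi)$, so $\nabla T$ is bounded.

Let $B=(\tr R_W)I-R_W$. This tensor is positive definite and divergence free on $S^2$. Put
\[\LL f=\tr\big(B(\nabla^2f+fI)\big)=\dv(B\nabla f)+(\tr B)f .\]
Then $\LL\varphi=2s_W$. For $f=x_j(\xi)\cdot\xi$ we have $\nabla^2f+fI=(d\nu)^{-1}$, and hence $\LL f=(H/\kappa)(x_j)$. By the area formula, $\LL T$ is integrable over the cells, and
\begin{equation}\label{cells}
\int_{\mathrm{cells}}\varphi\,\LL T\,d\xi\leq\int_{S^2}\varphi(\xi)\sum_{\nu(x)=\xi}\frac{H^+(x)}{|\kappa(x)|}\,d\xi=\int_\Sigma H^+\varphi(\nu)\,d\HH^2 .
\end{equation}

{\it Step 3.} Let $\xi$ lie on an arc, let $y$ be as in (\ref{formula}), and let $\xi_s$, $s\geq0$, be a unit speed great circle which leaves the arc transversally at $\xi_0=\xi$. We claim that
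\begin{equation}\label{super}
T(\xi_s)\leq y\cdot\xi_s+o(s)\qquad\mbox{as }s\to0^+ .
\end{equation}
Each point $x_j(\xi_s)$ of $\nu^{-1}(\xi_s)$ tends to a point $z_j\in N$. The derivative of $(x_j(\xi_s)-z_j)\cdot\xi_s$ is $(x_j(\xi_s)-z_j)\cdot\xi_s'=o(1)$. So this quantity is $o(s)$, and hence so is $(x_j(\xi_s)-z_j)\cdot\xi$. By the triangulation theorem for semialgebraic functions \cite{shiota}, $F$ has a triangulation in which $x\cdot\xi$ is affine on simplices. Thus $z_j$ can be joined to $x_j(\xi_s)$ by a path in $F$ of diameter $o(1)$ along which $x\cdot\xi$ is monotone. All points $p$ of this path satisfy $(p-z_j)\cdot\xi_s=o(s)$, uniformly in $p$.

Attach the points $x_j(\xi_s)\notin N$ to the tree of Step 1 by these paths, and apply (\ref{tree}) in the direction $\xi_s$. Each new vertex and its edge together contribute $o(s)$. On an old edge, the minimum of $p\cdot\xi$ is attained only at the starting point $x$, so the minimum of $p\cdot\xi_s$ is $x\cdot\xi_s+o(s)$. This proves (\ref{super}).

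By (\ref{super}) and lower semicontinuity, $T$ is continuous across the arcs. Let $e$ be a unit normal of the arc at $\xi$ and let $g^\pm$ be the limits of $\nabla T$ from the sides to which $\pm e$ point. For every tangent vector $\tau$ of $S^2$ with $\tau\cdot e>0$, (\ref{super}) gives $g^+\cdot\tau\leq y\cdot\tau\leq g^-\cdot\tau$. Hence $g^+-g^-=-a\,e$ with $a\geq0$. Now apply Green's formula on each cell. The finitely many exceptional points do not contribute, because $T$ and $\nabla T$ are bounded. We find
\[2\,w(\Sigma)\leq\int_{S^2}T\,\LL\varphi\,d\xi=\int_{\mathrm{cells}}\varphi\,\LL T\,d\xi-\int_{\mathrm{arcs}}a\,\varphi\,Be\cdot e\,d\HH^1,\]
and (\ref{topineq}) follows from (\ref{cells}).
\end{proof}

From now on $W$ is again arbitrary. Since inner parallel sets may be disconnected, we define, for compact $A$,
\[w_*(A)=\inf\Big\{\sum_{i=1}^kw(D_i):\ A\subseteq D_1\cup\dots\cup D_k,\ D_i\mbox{ compact and convex}\Big\},\]
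with $w_*(\emptyset)=0$. If $D_1$ and $D_2$ have a common point, then
\begin{equation}\label{merge}
w(\conv(D_1\cup D_2))\leq w(D_1)+w(D_2),
\end{equation}
as one sees by taking this point as the origin. It therefore suffices to consider coverings by pairwise disjoint sets.

\begin{lemma}\label{parallel}
If $A$ is compact and nonempty and $t>0$, then
\[w_*(A+tW)\geq w_*(A)+3t\omega+\min\{w(A)-w_*(A),\,3t\omega\}.\]
\end{lemma}

\begin{proof}
Cover $A+tW$ by disjoint compact convex sets $D_1,\dots,D_k$, all of which meet it. For $x\in A$, the connected set $x+tW$ lies in a single $D_i$. Hence the convex sets $D_i'=\{x:x+tW\subseteq D_i\}$ are nonempty and cover $A$, and $w(D_i)\geq w(D_i')+3t\omega$. So $\sum w(D_i)$ is at least $w(A)+3t\omega$ if $k=1$, and at least $w_*(A)+6t\omega$ if $k\geq2$.
\end{proof}

The next lemma shows that one convex piece is as good as several. The use of Minkowski combinations with the convex hull is in the spirit of the connectedness proof in \cite{dpg}.

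\begin{lemma}\label{one}
If $A$ is compact and $V(A)>0$, then there is a convex body $Q\subseteq\conv A$ such that $V(Q)\geq V(A)$ and $w(Q)\leq w_*(A)$.
\end{lemma}

\begin{proof}
Put $G=\conv A$. By the Blaschke selection theorem, it suffices to prove the assertion with $w_*(A)$ replaced by the cost $\sum w(D_i)$ of a fixed covering by $k_0$ convex subsets of $G$. For the same reason we may then assume that $W$ is smooth.

Among all families of at most $k_0$ compact convex subsets of $G$ whose union has volume at least $V(A)$, there is one of least cost. Choose such a family $D_1,\dots,D_k$ with $k$ minimal. By (\ref{merge}), its members are pairwise disjoint, and they have interior points. We assume that $k\geq2$ and derive a contradiction.

Let $\Omega_i=\{h_{D_i}<h_G\}$. We claim that, for some $\lambda>0$ and all $i$,
\begin{equation}\label{EL}
\lambda S_{D_i}\geq S_W\ \mbox{ on }S^2,\qquad\lambda S_{D_i}=S_W\ \mbox{ on }\Omega_i .
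\end{equation}
Consider the convex cone of all $k$-tuples $\psi$ of continuous functions such that $\psi_i^+$ has compact support in $\Omega_i$. Put $a(\psi)=\sum\int\psi_i\,dS_{D_i}$ and $b(\psi)=\sum\int\psi_i\,dS_W$. For small $\varepsilon>0$, the bodies $[h_{D_i}+\varepsilon\psi_i]$ are disjoint and lie in $G$. By (\ref{alek}), there is no $\psi$ with $a(\psi)>0>b(\psi)$. Separation in $\R^2$ gives $\alpha,\beta\geq0$, not both zero, with $\beta b\geq\alpha a$ on the cone. The choice $\psi_i=-1$ shows that $\alpha>0$. If $\beta=0$, then $h_{D_1}=h_G$ on the support of $S_{D_1}$, which forces $D_1=G$ and is impossible. So (\ref{EL}) holds with $\lambda=\alpha/\beta$.

Let $D=\conv(D_1\cup D_2)$. By (\ref{hull}) and (\ref{EL}), $\lambda s_D\geq s_W$. We enlarge $D_1$ and shrink $D_2$. First put $Y_s=(1-s)D_1+sD$ for $0\leq s\leq1$. By (\ref{root}), $\lambda S_{Y_s}\geq S_W$. Since $h_D\geq h_{D_1}$, (\ref{alek}) shows that $V(Y_s)$ is strictly increasing and that
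\begin{equation}\label{grow}
w(Y_s)-w(D_1)\leq\lambda\big(V(Y_s)-V(D_1)\big).
\end{equation}

Next put $f=h_D-h_{D_2}\geq0$ and $Q_t=[h_{D_2}-tf]$. As long as $Q_t\neq\emptyset$,
\begin{equation}\label{wq}
0\leq w(Q_t)\leq w(D_2)-t\int f\,dS_W .
\end{equation}
Hence there is a finite $t_*$ such that $Q_t$ is a convex body for $t<t_*$ and $V(Q_{t_*})=0$. The sets $Q_t$ vary continuously on $[0,t_*]$. For $t<t_*$, the measure $S_{Q_t}$ is concentrated on $Z_t=\{h_{Q_t}=h_{D_2}-tf\}$. Moreover, $Q_t+tD\subseteq(1+t)D_2$, and the support functions of these two bodies agree on $Z_t$. Since $\{f>0\}\subseteq\Omega_2$, (\ref{local}) and (\ref{EL}) give
\[\lambda S_{Q_t}\leq\lambda S_{Q_t+tD}\leq(1+t)^2S_W\qquad\mbox{on }Z_t\cap\{f>0\}.\]
On this set $S_{Q_t}$ is therefore absolutely continuous, and by (\ref{root}),
\[\sqrt{\lambda s_{Q_t}}\leq(1+t)\sqrt{s_W}-t\sqrt{\lambda s_D}\leq\sqrt{s_W}\qquad\mbox{a.e.}\]
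Thus $\lambda\int f\,dS_{Q_t}\leq\int f\,dS_W$. Now (\ref{alek}) and (\ref{wq}) yield
\begin{equation}\label{shrink}
\lambda\big(V(D_2)-V(Q_t)\big)\leq w(D_2)-w(Q_t),\qquad0\leq t\leq t_* .
\end{equation}

As $V(D)\geq V(D_1)+V(D_2)$, there is a continuous function $s(t)$ with $V(Y_{s(t)})+V(Q_t)=V(D_1)+V(D_2)$. Replace $D_1,D_2$ by $Y_{s(t)},Q_t$, and increase $t$ until two members of the family meet or $t=t_*$. The volume of the union is unchanged. By (\ref{grow}) and (\ref{shrink}), the cost has not increased. We can now merge two members or discard $Q_{t_*}$, which contradicts the minimality of $k$.
\end{proof}

\section{Inner parallel sets of outward minimizing sets}

Let $E=E^\circ$ be a nonempty outward minimizing set. With $\|\cdot\|$ denoting the gauge function of $W$, put
\[u(x)=\min_{z\notin E}\|z-x\|,\qquad E_s=\{u\geq s\}=\{x:x+s\inte W\subseteq E\},\quad s>0 .\]
The sets $E_s$ are compact, and
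\begin{equation}\label{nest}
E_r+(r-s)W\subseteq E_s\qquad\mbox{for }0<s<r .
\end{equation}
The function $u$ is Lipschitz and $\varphi(-\nabla u)=1$ a.e.\ in $E$. Hence its positive levels are null sets, and by (\ref{coarea}),
\begin{equation}\label{vol}
V(E)-V(E_r)=\int_0^rP(E_s)\,ds .
\end{equation}

Each $E_s$ is outward minimizing. To see this, let $G\supseteq E_s$ be the intersection of the sets $E-y$, where $y$ runs through a countable dense subset of $s\inte W$. Then $G$ is outward minimizing. By the continuity of translations in $L^1$, $V((G+y)\setminus E)=0$ for every $y\in sW$. By Fubini's theorem, $V((x+sW)\setminus E)=0$ for almost every $x\in G$. Such a point $x$ lies in $E_s$, because $E=E^\circ$.

\begin{lemma}\label{decay}
For almost every $s>0$,
\begin{equation}\label{decayineq}
P(E)-P(E_s)\geq2\int_0^sw_*(E_\tau)\,d\tau .
\end{equation}
\end{lemma}

\begin{proof}
Assume first that $W$ is smooth. Then $g=-u$ is locally semiconvex in $E$, so $\nabla g$ has locally bounded variation there. Let $D^2g$ be the density of the absolutely continuous part of its derivative, which agrees a.e.\ with its approximate differential. The map $Z(p)=\varphi(p)\nabla\varphi(p)$, with $Z(0)=0$, is Lipschitz. Put
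\[\alpha=\varphi(\nabla g)\tr\big(D^2\varphi(\nabla g)\,D^2g\big),\qquad\beta=D^2g\big(\nabla\varphi(\nabla g),\nabla\varphi(\nabla g)\big).\]
By the chain rule, the absolutely continuous part of the measure $\dv Z(\nabla g)$ has density $\alpha+\beta$. Differentiating $\varphi(\nabla g)=1$ shows that $\beta=0$ a.e.

Let $\zeta\geq0$ be smooth with compact support in $E$. Since the sets $\{u>s\}$ are outward minimizing, (\ref{coarea}) gives $\int\varphi(\nabla g-\varepsilon\nabla\zeta)\,dx\geq\int\varphi(\nabla g)\,dx$ for $\varepsilon>0$. Letting $\varepsilon\to0$, we get $\dv Z(\nabla g)\geq0$ in $E$. Hence $\alpha\geq0$ a.e.

Let $u_k=-g_k$ be standard mollifications of $u$. Define $\alpha_k$ and $\beta_k$ by the formulas above with $g_k$ in place of $g$, and as zero where $\nabla g_k=0$. Then $\dv Z(\nabla g_k)=\alpha_k+\beta_k$ a.e., and $\alpha_k\to\alpha$ and $\beta_k\to0$ a.e.\ in $E$. The matrices $\varphi D^2\varphi$ and $\nabla\varphi\otimes\nabla\varphi$ are bounded and positive semidefinite. By semiconvexity, $\alpha_k$ and $\beta_k$ are therefore bounded from below on compact subsets of $E$, uniformly in large $k$. So their negative parts tend to zero in $L^1_{\mathrm{loc}}(E)$. For $0\leq\eta\in C_0^\infty(0,\infty)$, integration by parts and (\ref{coarea}) give
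\begin{equation}\label{upper}
\limsup_{k\to\infty}\int\eta(u_k)\,\alpha_k^+\,dx\leq\lim_{k\to\infty}\int\eta'(u_k)\,\varphi(\nabla g_k)^2\,dx=\int_0^\infty\eta'(s)P(E_s)\,ds .
\end{equation}

If $s>0$ is a regular value of $u_k$, then $\{u_k\geq s\}$ is a smooth compact domain with outer normal $\nu=\nabla g_k/|\nabla g_k|$. On its boundary, $\alpha_k=|\nabla u_k|\,\varphi(\nu)H$. Apply Lemma \ref{top} to the outer boundary of each of its components. By Sard's theorem and the coarea formula,
\begin{equation}\label{lower}
\int\eta(u_k)\,\alpha_k^+\,dx\geq2\int_0^\infty\eta(s)\,w_*(\{u_k\geq s\})\,ds\geq2\int_0^\infty\eta(s)\,w_*(E_{s+\delta_k})\,ds,
\end{equation}
where $\delta_k=\|u_k-u\|_\infty\to0$. The function $w_*(E_s)$ is bounded and monotone. By (\ref{upper}) and (\ref{lower}), the distributional derivative of $P(E_s)+2\int_0^sw_*(E_\tau)\,d\tau$ is nonpositive. Since $P(E_s)\leq P(E)$ for all $s>0$, this proves (\ref{decayineq}) for smooth $W$.

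For general $W$ and $q>1$, choose a smooth $W'$ with $W\subseteq W'\subseteq qW$, and mark by a prime the objects formed with $W'$. Let $G\supseteq E$ be outward minimizing for $P'$, with $P'(G)\leq P'(E)\leq qP(E)$. Then $G'_{\tau/q}\supseteq E_\tau$. Hence $w_*'(G'_{\tau/q})\geq w_*(E_\tau)$ and, as $E_\tau$ is outward minimizing, $P'(G'_{\tau/q})\geq P(E_\tau)$. The smooth case gives
\[qP(E)-P(E_s)\geq\frac2q\int_0^sw_*(E_\tau)\,d\tau\]
for almost every $s$. Now let $q\to1$ along a sequence.
\end{proof}

\section{Proof of the main results}

For centered $\sigma$, write $L=L_\sigma$ and $K=W+L$. Since $S_L=S_W+\sigma$, we have
\[w(L)+\int h_L\,d\sigma=3V(L),\qquad P(L)=3\omega+\int\varphi\,d\sigma .\]
Together with (\ref{steiner}), this yields
\begin{equation}\label{cdef}
c(\sigma):=J_\sigma(K)=2V(L)+2\omega+\int\varphi\,d\sigma
\end{equation}
and
\begin{equation}\label{ident}
V(K)+\int h_K\,d\sigma=2c(\sigma).
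\end{equation}
By (\ref{ident}), $2P(K)-3V(K)+\int h_K\,d\sigma=0$. So $t=1$ is the only positive critical point of the cubic $J_\sigma(tK)$, and
\begin{equation}\label{maxK}
\max_{t>0}J_\sigma(tK)=c(\sigma).
\end{equation}

\begin{proof}[Proof of Theorem \ref{ineq}]
As $J_\sigma$ is translation invariant, (\ref{maxK}) shows that homothets of $K$ give equality. By (\ref{star}), $J_\sigma(tE^*)\leq J_\sigma(tE)$ for all $t>0$, with strict inequality unless $E^*=E$. We may therefore assume that $E$ is outward minimizing. The volume $V((tE)_1)=t^3V(E_{1/t})$ is continuous in $t$, vanishes for small $t$, and tends to infinity with $t$. After a dilation, we may thus assume that $A=E_1$ satisfies
\[V(A)=V(L).\]
We show that $J_\sigma(E)\geq c(\sigma)$, with equality only if $E$ is a translate of $K$.

By (\ref{vol}), Lemma \ref{decay}, (\ref{nest}), and Lemma \ref{parallel},
\begin{equation}\label{chain}
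\begin{split}
P(E)-V(E)+V(A)&=\int_0^1\big(P(E)-P(E_s)\big)\,ds\geq2\int_0^1(1-s)\,w_*(E_s)\,ds\\
&\geq2\int_0^1(1-s)\big(w_*(A)+3(1-s)\omega\big)\,ds=w_*(A)+2\omega .
\end{split}
\end{equation}
Since $A+\inte W\subseteq E$,
\begin{equation}\label{supp}
\int h_E\,d\sigma\geq\int h_A\,d\sigma+\int\varphi\,d\sigma .
\end{equation}
Let $Q$ be the body associated with $A$ by Lemma \ref{one}. Then, by (\ref{mink}),
\begin{equation}\label{core}
w_*(A)+\int h_A\,d\sigma\geq w(Q)+\int h_Q\,d\sigma=\int h_Q\,dS_L\geq3V(L).
\end{equation}
Adding (\ref{chain}), (\ref{supp}), and (\ref{core}), and using (\ref{cdef}), we obtain $J_\sigma(E)\geq c(\sigma)$.

Suppose that equality holds. Then it holds throughout (\ref{chain})--(\ref{core}). The last term in Lemma \ref{parallel} forces $w_*(A)=w(A)$, so (\ref{core}) gives $\int h_A\,dS_L=3V(L)$. Since $V(\conv A)\geq V(L)$, it follows from (\ref{mink}) and its equality condition that $\conv A$ is a translate of $L$. As $A$ is closed and $V(A)=V(L)$, we have $A=\conv A$. After a translation, $A=L$ and $\inte K\subseteq E$. Equality in (\ref{chain}) also gives
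\[P(E)=P(E_s)+2\int_0^s\big(w(L)+3(1-\tau)\omega\big)\,d\tau\qquad\mbox{for a.e. }s\in(0,1).\]
Given $\varepsilon>0$, the outward minimizing set $E_s$ lies in $L+\varepsilon W$ for $s$ close to $1$, and then $P(E_s)\leq P(L+\varepsilon W)$. Letting $s\to1$ and $\varepsilon\to0$ and using (\ref{steiner}), we get $P(E)\leq P(K)$. Equality in (\ref{supp}) means that $\int h_E\,d\sigma=\int h_K\,d\sigma$. Now $J_\sigma(E)=J_\sigma(K)$ implies $V(E)\leq V(K)$, and hence $E=K$.
\end{proof}

It remains to find the pressure which belongs to a given container and volume.

\begin{proof}[Proof of Theorem \ref{main}]
We start with the converse and with uniqueness. Let $K_0=r(W+L)\subseteq C$ be as in (\ref{form}) and put $\sigma=S_L-S_W$. Suppose that $E\subseteq C$ satisfies $V(E)=V(K_0)$ and $P(E)\leq P(K_0)$. Since
\[\int h_E\,d\sigma\leq\int h_C\,d\sigma=\int h_{K_0}\,d\sigma,\]
(\ref{maxK}) gives $J_\sigma(tE)\leq J_\sigma(tK_0)\leq c(\sigma)$ for all $t>0$. By Theorem \ref{ineq}, $E$ is homothetic to $K_0$, and hence a translate of it.

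We now construct such a body $K_0$ of volume $v$. For centered $\sigma$, put $p(\sigma)=\int h_C\,d\sigma$ and
\begin{equation}\label{dual}
\Phi(\sigma,v)=\min_{t>0}\frac{c(\sigma)+t^3v-t\,p(\sigma)}{t^2}.
\end{equation}
The minimum is attained at the unique positive root $t=t(\sigma)$ of
\begin{equation}\label{cubic}
vt^3+p(\sigma)\,t=2c(\sigma).
\end{equation}
We place the centroid of $L_\sigma$ at the origin. Then $L_\sigma$, $c$, $p$, $t$, and $\Phi$ are weakly continuous in $\sigma$.

We claim that $\Phi(\cdot,v)$ attains its maximum. Since $C$ has interior points and $\sigma$ is centered, $\sigma(S^2)$ and $\int\varphi\,d\sigma$ are bounded by constant multiples of $p=p(\sigma)$. By (\ref{mink}),
\[p+w(C)=\int h_C\,dS_{L_\sigma}\geq3V(C)^{1/3}V(L_\sigma)^{2/3}.\]
For $t=(p/3v)^{1/2}$ and $p\to\infty$, the numerator in (\ref{dual}) is therefore at most
\[2(p/3)^{3/2}\big(V(C)^{-1/2}-v^{-1/2}\big)+O(p).\]
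This is negative for large $p$, whereas $\Phi(0,v)>0$. The claim follows by weak compactness.

Let $\sigma$ be a maximizer, and put $L=L_\sigma$, $K=W+L$, and $t=t(\sigma)$. For a centered measure $\sigma'$, let $\sigma_\varepsilon=\sigma+\varepsilon(\sigma'-\sigma)$, $L_\varepsilon=L_{\sigma_\varepsilon}$, and $t_\varepsilon=t(\sigma_\varepsilon)$, where $0<\varepsilon<1$. By (\ref{mink}),
\[3V(L_\varepsilon)=\int h_{L_\varepsilon}\,dS_{L_\varepsilon}\geq3V(L_\varepsilon)^{1/3}V(L)^{2/3}+\varepsilon\int h_{L_\varepsilon}\,d(\sigma'-\sigma).\]
Since $L_\varepsilon\to L$, this and (\ref{cdef}) imply
\[\liminf_{\varepsilon\to0^+}\frac{c(\sigma_\varepsilon)-c(\sigma)}{\varepsilon}\geq\int(h_L+\varphi)\,d(\sigma'-\sigma)=\int h_K\,d(\sigma'-\sigma).\]
On the other hand, using $t_\varepsilon$ as a competitor in (\ref{dual}), we have
\[0\geq t_\varepsilon^2\big(\Phi(\sigma_\varepsilon,v)-\Phi(\sigma,v)\big)\geq c(\sigma_\varepsilon)-c(\sigma)-\varepsilon t_\varepsilon\int h_C\,d(\sigma'-\sigma).\]
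Hence $\int(h_K-th_C)\,d(\sigma'-\sigma)\leq0$. Taking $\sigma'=0$ and $\sigma'=2\sigma$, we conclude that
\begin{equation}\label{slack}
\int(h_K-th_C)\,d\sigma=0,\qquad\int(h_K-th_C)\,d\sigma'\leq0\quad\mbox{for all centered }\sigma' .
\end{equation}

Choose $y\in\R^3$ which minimizes $\max_{S^2}(h_{K+y}-th_C)$. The origin lies in the convex hull of the set on which this maximum is attained, since otherwise the maximum could be lowered by moving $y$. So this set carries a centered probability measure, and by (\ref{slack}) the maximum is at most zero. Thus $K_0=t^{-1}(K+y)\subseteq C$. By the first part of (\ref{slack}), $\sigma$ is concentrated on $\{h_{K_0}=h_C\}$. Finally, (\ref{ident}), (\ref{slack}), and (\ref{cubic}) give
\[V(K)=2c(\sigma)-t\,p(\sigma)=t^3v .\]
So $K_0$ has volume $v$ and is of the form (\ref{form}).
\end{proof}

\section{Applications}

We conclude with three consequences of Theorems \ref{main} and \ref{ineq}.

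\vspace{0.4cm}

{\it Polyhedral containers}

\begin{proof}[Proof of Corollary \ref{poly}]
The case $v=V(C)$ of the first assertion is trivial, so let $v<V(C)$. Let $u_1,\dots,u_m$ be the outer unit facet normals of $C$. Using the normal fan of $C$, write every $\xi\in S^2$ as $\sum a_i(\xi)u_i$, with bounded Borel functions $a_i\geq0$ such that $h_C(\xi)=\sum a_i(\xi)h_C(u_i)$. Let $\sigma$ maximize $\Phi(\cdot,v)$ and let $\sigma'$ be the measure with mass $\int a_i\,d\sigma$ at $u_i$. Then $\sigma'$ is centered, $p(\sigma')=p(\sigma)$, and $\int h_Q\,d\sigma'\geq\int h_Q\,d\sigma$ for every convex body $Q$. By (\ref{mink}),
\[3V(L_{\sigma'})\geq\int h_{L_{\sigma'}}\,dS_{L_\sigma}\geq3V(L_{\sigma'})^{1/3}V(L_\sigma)^{2/3}.\]
Hence $c(\sigma')\geq c(\sigma)$, and $\sigma'$ is a maximizer as well. By the proof of Theorem \ref{main}, the minimizer is homothetic to $W+L_{\sigma'}$. If $W$ is a polytope, then $S_W+\sigma'$ has finite support, so $L_{\sigma'}$ is a polytope. If $C$ is a tetrahedron, then every centered measure on its four normals equals $S_{sC}$ for some $s\geq0$.
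\end{proof}

\vspace{0.2cm}

{\it The isoperimetric profile}

\vspace{0.2cm}

Let $I(v)$ be the least surface energy of a subset of $C$ of volume $v$. As long as a homothet of $W$ of volume $v$ fits into $C$, the function $I^{3/2}$ is linear.

\begin{corollary}
For $0<v<V(C)$, we have $I(v)=\max_\sigma\Phi(\sigma,v)$. The function $I^{3/2}$ is convex on $(0,V(C))$.
\end{corollary}

\begin{proof}
Theorem \ref{ineq}, applied to a minimizer, gives $I(v)\geq\Phi(\sigma,v)$ for every centered $\sigma$. For the maximizer in the proof of Theorem \ref{main}, $\Phi(\sigma,v)=P(K)/t^2=I(v)$. Now fix $\sigma$ and let $t(v)$ be the root of (\ref{cubic}), which decreases in $v$. Then $\partial_v\Phi=t$ and $t^2\Phi=3c-2pt$. So the derivative of $\max\{\Phi,0\}^{3/2}$ is $\frac32\max\{3c-2pt,0\}^{1/2}$, which is nondecreasing in $v$. Thus $I^{3/2}$ is a supremum of convex functions.
\end{proof}

\vspace{0.2cm}

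{\it Movable walls}

\vspace{0.2cm}

The container may also be part of the unknown. Let $\Psi$ be a function on convex bodies, with values in $(-\infty,\infty]$, which is nondecreasing with respect to inclusion. Examples are the diameter, the circumradius, the mean width, and the energy of flat walls pressed against the crystal by springs.

\begin{corollary}
If $E$ minimizes $P(E)+\Psi([h_E])$ among the bounded subsets of $\R^3$ of a given positive volume, and the minimum is finite, then $E$ is convex.
\end{corollary}

\begin{proof}
Since $\Psi$ is monotone, $E$ has least surface energy among the subsets of $C=[h_E]$ of its volume. Either $E=C$, or Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ac} F. Alter and V. Caselles, {\it Uniqueness of the Cheeger set of a convex body}, Nonlinear Anal. {\bf 70} (2009), 32--44.

\bibitem{acc} F. Alter, V. Caselles, and A. Chambolle, {\it A characterization of convex calibrable sets in $\R^N$}, Math. Ann. {\bf 332} (2005), 329--366.

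\bibitem{afp} L. Ambrosio, N. Fusco, and D. Pallara, {\it Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{besi} A. S. Besicovitch, {\it A variant of a classical isoperimetric problem}, Quart. J. Math. Oxford {\bf 20} (1949), 84--94.

\bibitem{bcr} J. Bochnak, M. Coste, and M.-F. Roy, {\it Real algebraic geometry}, Springer, 1998.

\bibitem{ccmn} V. Caselles, A. Chambolle, S. Moll, and M. Novaga, {\it A characterization of convex calibrable sets in $\R^N$ with respect to anisotropic norms}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 25} (2008), 803--832.

\bibitem{dpg} G. De Philippis and M. Goldman, {\it A two-point function approach to connectedness of drops in convex potentials}, Comm. Anal. Geom. {\bf 30} (2022).

\bibitem{fm} A. Figalli and F. Maggi, {\it On the shape of liquid drops and crystals in the small mass regime}, Arch. Ration. Mech. Anal. {\bf 201} (2011), 143--207.

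\bibitem{foma} M. Fogagnolo and L. Mazzieri, {\it A sharp total mean curvature inequality in $\R^3$}, arXiv:2612.06586.

\bibitem{klr} B. Kawohl and T. Lachand-Robert, {\it Characterization of Cheeger sets for convex subsets of the plane}, Pacific J. Math. {\bf 225} (2006), 103--118.

\bibitem{lns} G. P. Leonardi, R. Neumayer, and G. Saracco, {\it The Cheeger constant of a Jordan domain without necks}, Calc. Var. Partial Differential Equations {\bf 56} (2017), Art. 164.

\bibitem{lili} J. Li and X. Li, {\it Minkowski inequality for surfaces}, arXiv:2612.06212.

\bibitem{luowei} T. Luo and Y. Wei, {\it Mean width and the Minkowski inequality for closed embedded surfaces}, arXiv:2612.11337.

\bibitem{maggi} F. Maggi, {\it Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{mccann} R. J. McCann, {\it Equilibrium shapes for planar crystals in an external field}, Comm. Math. Phys. {\bf 195} (1998), 699--723.

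\bibitem{miura} T. Miura, {\it Topping's diameter conjecture for immersed surfaces}, arXiv:2611.01589.

\bibitem{nss} M. Novaga, A. Sobolevski, and E. Stepanov, {\it Droplet condensation and isoperimetric towers}, Pacific J. Math. {\bf 262} (2013), 457--480.

\bibitem{rosales} C. Rosales, {\it Isoperimetric regions in rotationally symmetric convex bodies}, Indiana Univ. Math. J. {\bf 52} (2003), 1201--1214.

\bibitem{schneider} R. Schneider, {\it Convex bodies: the Brunn--Minkowski theory}, second expanded edition, Cambridge University Press, 2014.

\bibitem{shiota} M. Shiota, {\it Geometry of subanalytic and semialgebraic sets}, Birkh\"auser, 1997.

\bibitem{sz} E. Stredulinsky and W. P. Ziemer, {\it Area minimizing sets subject to a volume constraint in a convex set}, J. Geom. Anal. {\bf 7} (1997), 653--677.

\bibitem{topping} P. M. Topping, {\it Sharp diameter estimates via integral geometry}, arXiv:2610.34367.

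\end{thebibliography}

\end{document}
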